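\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Oct}{\mathbb{O}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Vh}{\mathcal{V}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tors}{\mathrm{tors}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

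\begin{document}

\title[Failure of the Lefschetz theorem for Chow groups]{Cobordism obstructions and the failure of the Lefschetz hyperplane theorem for integral Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Lefschetz hyperplane theorem fails for Chow groups with integral coefficients in every codimension $p\ge 2$.
We construct smooth projective complex varieties $X$ with smooth very ample divisors $Y$ of dimension greater than $2p$ such that $\CH^p(X)\to\CH^p(Y)$ is not surjective, and for $p\ge 3$ such that it is not injective.
The cokernel can contain elements of any given finite order. In codimension two these are represented by cycles with nontrivial Abel--Jacobi invariant.
If $p$ is a power of two, the dimension of $Y$ can be as large as $4p-2$. In this case a class which complex cobordism shows to be non-algebraic on $X$ becomes algebraic on $Y$.
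\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

One of the oldest ways to study the subvarieties of a projective manifold is to compare them with those of a hyperplane section.
Let $X$ be a smooth projective complex variety and let $Y\subset X$ be a smooth ample divisor of dimension $n$.
A cycle of codimension $p$ on $X$ has a class in Deligne cohomology, the middle term of the exact sequence
\begin{equation}\label{eq:deligne}
0\to J^{2p-1}(X)\to H^{2p}_{\Dh}(X;\Z(p))\to \Hdg^{2p}(X)\to 0.
\end{equation}
For $2p<n$, the Lefschetz hyperplane theorem identifies \eqref{eq:deligne} with the corresponding sequence for $Y$.
For $p=1$ this gives the Grothendieck--Lefschetz theorem on Picard groups.
In \cite{Hartshorne} Hartshorne asked whether, more generally, the restriction map
\begin{equation}\label{eq:restriction}
\rho\colon \CH^p(X)\to \CH^p(Y)
\end{equation}
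is an isomorphism for $2p<n$.
With rational coefficients this is the weak Lefschetz conjecture for Chow groups, see Nori \cite{Nori} and Paranjape \cite{Paranjape}. It is predicted by the conjectures of Bloch and Beilinson, and an infinitesimal version is studied in \cite{PR}.

With integral coefficients, cycles have finer invariants than their Deligne classes.
Totaro \cite{Totaro} showed that the cycle class factors through complex cobordism.
Hopkins and Quick \cite{HoQ} constructed a cobordism analog of \eqref{eq:deligne}, and Haus and Quick \cite{HQ} defined fundamental classes in the resulting groups $MU^{2p}(p)(X)$ for all proper holomorphic maps.
As discussed in \cite[\S 8]{HQ}, algebraic classes lie in the image of the group $\Hdg^{2p}_{MU}(X)$ under the Thom morphism $\tau\colon MU^*(X)\to H^*(X;\Z)$, and one expects such refinements to reveal phenomena which Deligne cohomology misses.
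These refined groups depend on the cohomology of $X$ in all degrees above $2p$. So there is no reason for them to satisfy a Lefschetz theorem. \\

The purpose of this paper is to show that this difference is reflected by actual cycles.
Our main result answers the integral form of Hartshorne's question negatively in every codimension $p\ge 2$.

\begin{theorem}\label{thm:main}
Let $p\ge 2$. In each of the following cases there is a smooth projective complex variety $X$ with a smooth very ample divisor $Y$ of dimension $n$ such that the map \eqref{eq:restriction} has the stated property.
\begin{enumerate}
\item Let $m\ge 2$ and $n\in\{2p+1,2p+2\}$, or let $m=3$ and $n\in\{2p+3,2p+4\}$. Then the cokernel of $\rho$ contains an element of order $m$. Here $X$ is a product of three elliptic curves and at most two projective spaces.
\item Let $n=2p+2q-2$, where $q$ is the largest power of $2$ with $q\le p$. Then the cokernel of $\rho$ contains an element of order $2$.
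\item Let $p\ge 3$ and $2p+2\le n\le 2p+8$. Then the kernel of $\rho$ contains an element of order $2$.
\end{enumerate}
\end{theorem}

All the cycles we construct are torsion, so the rational conjecture is not affected.
Over fields which are not algebraically closed, surjectivity is known to fail: Karpenko \cite{Karpenko} found torsion in $\CH^2$ of anisotropic Pfister quadrics of dimension $6$, and Rost determined the torsion for all Pfister quadrics (see \cite{KM}).
To our knowledge no counterexample over an algebraically closed field was known.

The smallest of our examples is easy to write down.
Let $B=E_1\times E_2\times E_3$ be a product of very general elliptic curves, and let $\eta_i$ be the pullback to $B$ of a line bundle of order two on $E_i$.
Let $M$ be sufficiently ample on $B$. For each subset $I\subset\{1,2,3\}$ choose a general section $s_I$ of $(M\otimes\bigotimes_{i\in I}\eta_i)\boxtimes\Oh(1)$ on $X=B\times\Pro^3$. Then
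\[
Y=\Big\{\sum\nolimits_I s_I^2=0\Big\}\subset X
\]
is a smooth very ample divisor of dimension $5$. It carries a $2$-torsion cycle of codimension two which does not come from $X$. This cycle is homologically trivial and has a nonzero Abel--Jacobi invariant.

The examples behind part (2) are detected by complex cobordism.

\begin{theorem}\label{thm:cobordism}
Let $p\ge 2$ be a power of $2$. There are a smooth projective variety $X$ of dimension $4p-1$, a class $\theta\in H^{2p}(X;\Z)$ of order $2$ and a smooth very ample divisor $Y\subset X$ such that $\theta$ is not in the image of $\tau$, while $\theta|_Y$ is the class of a $2$-torsion cycle in $\CH^p(Y)$.
\end{theorem}

In particular, the isomorphism $\Hdg^{2p}(X)\cong\Hdg^{2p}(Y)$ respects neither the subgroup of algebraic classes nor the subgroup $\tau(\Hdg^{2p}_{MU})$. \\

We now explain where the new cycles come from.
Call a cohomology class on a variety $V$ \emph{generically trivial} if it vanishes in the Galois cohomology of the function field $\C(V)$.
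The Lefschetz theorem says that a class of small degree cannot vanish on $Y$ unless it vanishes on $X$. The key point is that it can become generically trivial, in a range of dimensions which is exponential in the degree.

\begin{theorem}\label{thm:splitting}
Let $k\ge 3$ and $m\ge 2$. Let $X$ be a smooth projective variety with $2\le\dim X<2^k$, and let $a_1,\dots,a_k\in H^1(X;\Z/m)$.
Then there is a smooth very ample divisor $Y\subset X$ on which $a_1\cup\dots\cup a_k$ is generically trivial.
For $m=k=3$ it suffices that $2\le \dim X<10$.
For $m=2$ the bound on $\dim X$ is optimal.
\end{theorem}

The divisor is defined by a norm form of the symbol $a_1\cup\dots\cup a_k$, evaluated at a general section of a very positive vector bundle.
The singular locus of the norm form has codimension $2^k$, and so a general section misses it. For $m=2$, in the next dimension a cobordism obstruction shows that no divisor exists.

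The algebraic ingredients are classical. Reduced norms of cyclic algebras are the splitting forms of Merkurjev and Suslin \cite{MS}, and iterated norm forms appear for example in \cite{KrM}.
The passage from a generically trivial symbol to a cycle by Milnor operations is taken from Voevodsky's proof of the Milnor conjecture \cite{Voe2}, see also \cite{Yagita}.
Pfister forms were used to construct unramified classes on complex varieties by Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and the relation between such classes and cycles of codimension two is developed in \cite{BO,CTV}.
What we add is the realization of these constructions on smooth \emph{ample} divisors in the Lefschetz range. \\

The paper is organized as follows.
In section \ref{sec:generic} we collect the results which turn generic triviality into statements about cycles.
In section \ref{sec:forms} we construct the norm forms, and in section \ref{sec:divisors} the corresponding divisors.
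The three parts of Theorem \ref{thm:main} are proved in sections \ref{sec:AJ}, \ref{sec:thom} and \ref{sec:kernel}.
In section \ref{sec:open} we describe what remains open.

\section{Cycles attached to generically trivial classes}\label{sec:generic}

We begin by stating the known results that we need.
Varieties are irreducible and defined over $\C$, and all fields contain $\C$.
We fix compatible roots of unity and omit Tate twists in singular and Galois cohomology.
We write $H^{i,q}(V;A)$ for motivic cohomology, so that $H^{2q,q}(V;A)=\CH^q(V)\otimes A$ for smooth $V$.

\subsection{Torsion cycles of codimension two}

The first result is due to Bloch \cite{Bloch} and to Merkurjev and Suslin \cite[\S 18]{MS}.

\begin{theorem}\label{thm:bloch}
For every smooth projective variety $V$ there is an injective homomorphism
\[
\lambda\colon \CH^2(V)_{\tors}\to H^3(V;\Q/\Z),
\]
compatible with pullbacks, whose image is the group of generically trivial classes.
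On homologically trivial cycles it agrees with the Abel--Jacobi map, where we identify $J^3(V)_{\tors}$ with $H^3(V;\Z)\otimes\Q/\Z$.
\end{theorem}

By the Merkurjev--Suslin theorem, $H^2(F;\Q/\Z)\cong K_2(F)\otimes\Q/\Z$ is divisible for every field $F$. Hence
\begin{equation}\label{eq:MS}
H^3(F;\Z/\ell)\to H^3(F;\Q/\Z)\quad\text{is injective for every prime }\ell .
\end{equation}
Classes which are not generically trivial are supplied by the following result from Gabber's appendix to \cite{CT}.

\begin{theorem}\label{thm:gabber}
Let $E_1,E_2,E_3$ be elliptic curves whose $j$-invariants are algebraically independent over $\Q$. Let $\ell$ be a prime and let $a_i\in H^1(E_i;\Z/\ell)$ be nonzero.
Then $a_1\times a_2\times a_3$ is not generically trivial on $E_1\times E_2\times E_3$.
\end{theorem}

\subsection{Unramified cohomology}

Let $V$ be a smooth variety and let $\pi$ be the morphism from its \'etale site to its Zariski site.
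Put $\Hh^q=R^q\pi_*\Z/2$ and $H^q_{\nr}(V)=H^0(V;\Hh^q)$. By \cite{BO}, this group injects into $H^q(\C(V);\Z/2)$.
By Voevodsky \cite{Voe2}, the motivic complex $\Z/2(q)$ is the truncation $(R\pi_*\Z/2)_{\le q}$.
The triangle $\Z/2(q-1)\to\Z/2(q)\to\Hh^q[-q]$ therefore gives an exact sequence
\begin{equation}\label{eq:BL}
H^{q,q-1}(V;\Z/2)\to H^q(V;\Z/2)\to H^q_{\nr}(V)\xrightarrow{\ \partial\ } H^{q+1,q-1}(V;\Z/2),
\end{equation}
which is natural for morphisms of smooth varieties.
A class $a$ in $H^1(V;\Z/2)=H^{1,1}(V;\Z/2)$ defines a morphism $R\pi_*\Z/2\to R\pi_*\Z/2[1]$, and hence a morphism between the truncation triangles. Thus
\begin{equation}\label{eq:linear}
\partial(u\cup a)=\partial(u)\cup a\quad\text{for all } u\in H^q_{\nr}(V).
\end{equation}

\subsection{Milnor operations}

Let $Q_i$ denote the Milnor operations in cohomology modulo $2$, and let $\beta$ be the integral Bockstein, whose reduction modulo $2$ is $Q_0$.
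The $Q_i$ are commuting derivations.
They have motivic versions of bidegree $(2^{i+1}-1,2^i-1)$ which are compatible with the realization map to singular cohomology \cite{Voe1}.
For $k\ge 3$ and $\alpha\in H^k(V;\Z/2)$ we put
\[
\theta(\alpha)=\beta Q_1\cdots Q_{k-3}\,\alpha\in H^{2q}(V;\Z),\qquad q=2^{k-2}.
\]
For $k=3$ this means $\theta(\alpha)=\beta\alpha$.

\begin{lemma}\label{lem:milnor}
Let $V$ be smooth and projective, and let $\alpha$ and $q$ be as above.
\begin{enumerate}
\item If $\alpha$ is generically trivial, then $\theta(\alpha)$ is the class of a cycle $z\in\CH^q(V)$ with $2z=0$.
\item If $Q_0Q_1\cdots Q_{k-2}\,\alpha\neq 0$, then $\theta(\alpha)$ is not in the image of $\tau$. In particular, $\theta(\alpha)$ is not algebraic and $\alpha$ is not generically trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), sequence \eqref{eq:BL} lifts $\alpha$ to a class $\delta\in H^{k,k-1}(V;\Z/2)$.
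The operation $Q_1\cdots Q_{k-3}$ has bidegree $(2^{k-1}-k-1,\,2^{k-2}-k+1)$, so it maps $\delta$ to $H^{2q-1,q}(V;\Z/2)$.
The motivic Bockstein of the resulting class is the required element of $H^{2q,q}(V;\Z)$.

For (2), note that $Q_{k-2}$ has odd degree and that the cohomology of $MU$ is concentrated in even degrees. So $Q_{k-2}$ vanishes on the reduction of every class in the image of $\tau$, whereas it maps the reduction of $\theta(\alpha)$ to $Q_0Q_1\cdots Q_{k-2}\,\alpha$.
Algebraic classes lie in the image of $\tau$ by resolution of singularities. The last assertion follows from (1).
\end{proof}

For every finite group $G$ and every $d\ge1$ there are a representation $R$ of $G$ and a smooth $G$-stable complete intersection $\widetilde X\subset\Pro(R)$ of dimension $d$ on which $G$ acts freely \cite[Proposition 6.6]{AH}.
We call $\widetilde X/G$ a \emph{Godeaux--Serre variety} for $G$. The following computation goes back to Atiyah and Hirzebruch.

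\begin{lemma}\label{lem:GS}
Let $X$ be a Godeaux--Serre variety of dimension $d$ for $(\Z/2)^k$. Let $a_1,\dots,a_k\in H^1(X;\Z/2)$ be the classes of the covering, and let $h$ be the first Chern class of the descent of $\Oh(1)$. Then
\[
\F_2[a_1,\dots,a_k,h]\to H^*(X;\Z/2)
\]
is bijective in degrees less than $d$ and injective in degree $d$.
If $d\ge 2^k-1$, then $Q_0Q_1\cdots Q_{k-2}(a_1\cdots a_k)$ is a nonzero class of degree $2^k-1$.
\end{lemma}

\begin{proof}
The inclusion $\widetilde X\to\Pro(R)$ is $d$-connected, and hence so is the induced map from $X$ to the Borel construction of $\Pro(R)$.
The projective bundle formula gives the first assertion.
Since $Q_i$ is a derivation with $Q_ia_j=a_j^{2^{i+1}}$, we have
\[
Q_0Q_1\cdots Q_{k-2}(a_1\cdots a_k)=\sum_{\sigma\in S_k}a_{\sigma(1)}\,a_{\sigma(2)}^2\cdots a_{\sigma(k)}^{2^{k-1}}.
\]
This is a nonzero polynomial of degree $2^k-1$.
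\end{proof}

\section{Splitting forms with small singular locus}\label{sec:forms}

Next we construct the equations of our divisors.
Let $G$ be a finite group. An \emph{invariant} $\alpha$ of $G$ assigns to each $G$-torsor $P$ over a field $F$ a class $\alpha(P)\in H^k(F;\Z/m)$, compatibly with field extensions.
For a $G$-variety $W$ we write $W_P=(P\times W)/G$ for its twist by $P$.

\begin{defn}\label{def:form}
Let $\Phi$ be a nonzero $G$-invariant homogeneous polynomial of degree at least $2$ on a representation $V$ of $G$, and let $W=\{\Phi=0\}$.
We call $\Phi$ a \emph{splitting form} for $\alpha$ if there is a dense open subset $W^\circ\subset W$, stable under $G$ and under scalar multiplication, such that
\[
W^\circ_P(F)\neq\emptyset\quad\Longrightarrow\quad\alpha(P)=0
\]
for every $G$-torsor $P$ over a field $F$.
The \emph{width} of $\Phi$ is the codimension in $V$ of the critical locus of $\Phi$.
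\end{defn}

By Euler's identity the critical locus of $\Phi$ is the singular locus of the scheme $W$.

A torsor under $(\Z/m)^k$ is given by Kummer classes $(c_1),\dots,(c_k)$ with $c_i\in F^*$. We call the invariant $\sigma_k=(c_1)\cup\dots\cup(c_k)$ the \emph{symbol}.

\begin{prop}\label{prop:forms}
For all $k\ge3$ and $m\ge2$, the symbol $\sigma_k$ has a splitting form of degree $m$ and width $2^k$.
\end{prop}

\begin{proof}
Let $\zeta$ be a primitive $m$-th root of unity.
The group $(\Z/m)^2$ acts on the matrix algebra $V_2=M_m(\C)$ by conjugation with $\mathrm{diag}(1,\zeta,\dots,\zeta^{m-1})$ and with the cyclic permutation matrix. Put $\Phi_2=\det$.
For $k\ge 3$, let $\chi_k$ be the standard character of the last factor of $(\Z/m)^k$ and define
\[
V_k=V_{k-1}\oplus(V_{k-1}\otimes\chi_k),\qquad \Phi_k(v',v'')=\Phi_{k-1}(v')-\Phi_{k-1}(v'').
\]
These forms are invariant and have degree $m$.
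The critical locus of $\det$ consists of the matrices of corank at least two and has codimension $4$.
The critical locus of $\Phi_k$ is the product of two copies of that of $\Phi_{k-1}$. Hence $\Phi_k$ has width $2^k$.

For $2\le i<k$, the space $V_k$ is a sum of $2^{k-i}$ blocks of the form $V_i\otimes\chi$.
We call a vector \emph{regular} if, for every such $i$, the form $\Phi_i$ is nonzero on each of its components in these blocks.
Let $W^\circ$ be the set of regular vectors in $W=\{\Phi_k=0\}$.
The hypersurface $W$ is integral, because its singular locus has codimension greater than $2$ in $V_k$.
The forms on the blocks have degree $m$ and involve only some of the variables, so none of them is divisible by $\Phi_k$. Therefore $W^\circ$ is dense in $W$.

Now let $P$ be a torsor over $F$. We keep the notation $\Phi_k$ for the twisted forms.
The twist of $V_2$ is a cyclic algebra $A$ with Brauer class $\pm\sigma_2$, and $\Phi_2$ becomes its reduced norm. For $k\ge 3$ the twisted form is
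\[
\Phi_k(v',v'')=\Phi_{k-1}(v')-c\,\Phi_{k-1}(v''),\qquad c=c_k^{\pm1}.
\]
We prove by induction that every regular $F$-point $v$ of the twist of $V_k$ has the following two properties:
\begin{itemize}
\item if $\Phi_k(v)\neq0$, then $\sigma_k\cup(\Phi_k(v))=0$;
\item if $\Phi_k(v)=0$ and $k\ge3$, then $\sigma_k=0$.
\end{itemize}
For $k=2$, a nonzero reduced norm is a product of norms from finite extensions which split $A$ \cite[\S 2.6]{GS}. So the claim follows from the projection formula.

For $k\ge3$, write $v=(v',v'')$ and put $b'=\Phi_{k-1}(v')$, $b''=\Phi_{k-1}(v'')$ and $x=cb''/b'$.
By induction, $\sigma_{k-1}\cup(b')=\sigma_{k-1}\cup(b'')=0$. Hence
\[
\sigma_k=\pm\,\sigma_{k-1}\cup(x)\qquad\text{and}\qquad\Phi_k(v)=b'(1-x).
\]
If $\Phi_k(v)=0$, then $x=1$ and $\sigma_k=0$.
Otherwise $\sigma_k\cup(b')=0$, and $\sigma_k\cup(1-x)=0$ by the Steinberg relation.
This completes the induction, and the second property shows that $\Phi_k$ is a splitting form.
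\end{proof}

At the prime $3$ one can do better by using Albert algebras.

\begin{prop}\label{prop:albert}
For $m=3$, the symbol $\sigma_3$ has a splitting form of degree $3$ and width $10$.
\end{prop}

\begin{proof}
On $V=V_2\oplus(V_2\otimes\chi_3)\oplus(V_2\otimes\chi_3^{-1})$ consider the invariant cubic form
\[
\Phi(v_0,v_1,v_2)=\det v_0+\det v_1+\det v_2-\mathrm{tr}(v_0v_1v_2).
\]
This is the norm of the complex Albert algebra. Its critical locus is the cone over the $16$-dimensional Cayley plane \cite[Chapter III]{Zak}, which has codimension $27-17=10$.
With the notation of the previous proof, the twisted form is
\[
\Nrd(v_0)+c\,\Nrd(v_1)+c^{-1}\Nrd(v_2)-\Trd(v_0v_1v_2),\qquad c=c_3^{\pm1}.
\]
This is the norm of the first Tits construction $J(A,c)$. It has a nontrivial zero only if $c$ is a reduced norm from $A$ \cite[\S 39]{KMRT}, and in that case $\sigma_3=0$ as above.
So we may take $W^\circ=W\setminus\{0\}$.
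\end{proof}

\section{Ample divisors which split an invariant}\label{sec:divisors}

We now evaluate a splitting form at a general section of a vector bundle.
It will be convenient to treat complete intersections first, and to convert them into divisors afterwards.

\begin{prop}\label{prop:ci}
Let $\Phi$ be a splitting form on $V$ of degree $d$ and width $w$ for an invariant $\alpha$ of $G$.
Let $P$ be a $G$-torsor over a smooth projective variety $X_0$, and let $\Vh=(P\times V)/G$ be the associated vector bundle.
Let $L$ be a very ample line bundle such that $\Vh\otimes L$ is globally generated.
Assume that
\[
\dim X_0=e+r+1\quad\text{with } r\ge0 \text{ and } 1\le e\le w-2.
\]
Then there are sections $s_0,\dots,s_r$ of $L^d$ whose common zero scheme $Z$ is a smooth variety of dimension $e$ with the following properties.
\begin{enumerate}
\item The invariant $\alpha$ vanishes on the fiber of $P$ over the generic point of $Z$.
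\item For every abelian group $A$, the map $H^i(X_0;A)\to H^i(Z;A)$ is bijective for $i<e$ and injective for $i=e$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $s_1,\dots,s_r$ general, so that they cut out a chain of smooth subvarieties ending in a variety $X'$ of dimension $e+1<w$.
Let $\mathbb{V}$ be the total space of $\Vh\otimes L$ over $X'$.
The form $\Phi$ defines a polynomial map $\Vh\otimes L\to L^d$. Let $\Wh\subset\mathbb{V}$ be its zero scheme, and let $\Wh^\circ\subset\Wh$ be the open subset defined by $W^\circ$.
Locally for the \'etale topology on $X'$, the triple $(\mathbb{V},\Wh,\Wh^\circ)$ is the product of $X'$ with $(V,W,W^\circ)$.

Put $\Gamma=H^0(X_0;\Vh\otimes L)$. The evaluation map $X'\times\Gamma\to\mathbb{V}$ is smooth and surjective. We choose a general $s\in\Gamma$ and set $s_0=\Phi(s)$, so that $Z=s^{-1}(\Wh)\subset X'$.

The singular locus of $\Wh$ has codimension $w>\dim X'$ in $\mathbb{V}$. Its preimage in $X'\times\Gamma$ therefore does not dominate $\Gamma$, and $s(X')$ misses it.
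The preimage of the smooth locus of $\Wh$ is smooth of codimension one in $X'\times\Gamma$. By generic smoothness, $Z$ is a smooth divisor in $X'$.
It is ample, hence nonempty and connected, and (2) follows from the Lefschetz theorem.

Finally, $\Wh\setminus\Wh^\circ$ has codimension at least two in $\mathbb{V}$. By the same dimension count, its preimage under $s$ has codimension at least two in $X'$.
So $s$ maps the generic point of $Z$ to $\Wh^\circ$. After trivializing $L$ at this point we obtain a $\C(Z)$-point of the twist of $W^\circ$. This proves (1).
\end{proof}

\begin{proof}[Proof of the existence assertions in Theorem \ref{thm:splitting}]
The classes $a_i$ define a torsor under $(\Z/m)^k$ on $X$. Apply Proposition \ref{prop:ci} with $r=0$ to the forms of Propositions \ref{prop:forms} and \ref{prop:albert}.
\end{proof}

To increase the codimension of our cycles we use the Cayley trick. The next lemma is a special case of its well-known effect on Chow groups, see for example \cite{Jiang}.

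\begin{lemma}\label{lem:cayley}
Let $s_0,\dots,s_r$ be sections of a very ample line bundle $H$ on a smooth projective variety $X_0$. Assume that their common zero scheme $Z$ is smooth of dimension $e=\dim X_0-r-1\geq 1$. Then
\[
Y=\{t_0s_0+\dots+t_rs_r=0\}\subset X=X_0\times\Pro^r
\]
is a smooth very ample divisor of dimension $e+2r$.
The kernel and the cokernel of $\CH^q(X_0)\to\CH^q(Z)$ inject into the kernel and the cokernel of $\CH^{q+r}(X)\to\CH^{q+r}(Y)$, respectively.
\end{lemma}

\begin{proof}
At a singular point of $Y$ all $s_i$ vanish and $\sum t_i\,ds_i=0$. This is impossible since $Z$ is smooth of codimension $r+1$.

Let $K=H\boxtimes\Omega^1_{\Pro^r}(1)$ be the kernel of $(t_0,\dots,t_r)\colon H^{\oplus(r+1)}\to H\boxtimes\Oh(1)$.
On $Y$, the tuple $(s_0,\dots,s_r)$ is a regular section of $K$ with zero scheme $Z\times\Pro^r$.
Let $i\colon Z\times\Pro^r\to Y$ be the inclusion, and let $\pr$ denote the projections $X\to X_0$ and $Z\times\Pro^r\to Z$.
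Then $i_*1=c_r(K)|_Y$, the normal bundle of $i$ is the restriction of $K$, and $\pr_*c_r(K)=(-1)^r$.

Define maps $f\colon\CH^q(X_0)\to\CH^{q+r}(X)$ and $g\colon\CH^q(Z)\to\CH^{q+r}(Y)$ by
\[
f(x)=c_r(K)\cdot\pr^*x,\qquad g(z)=i_*\pr^*z.
\]
They commute with restriction by the projection formula.
The maps $(-1)^r\pr_*$ and $(-1)^r\pr_*i^*$ in the opposite direction also commute with restriction. By the self-intersection formula they are left inverses of $f$ and $g$.
So the first restriction map is a direct summand of the second.
\end{proof}

\section{New torsion cycles and their Abel--Jacobi invariants}\label{sec:AJ}

In this section we prove the first part of Theorem \ref{thm:main}.
Let $B=E_1\times E_2\times E_3$ be as in Theorem \ref{thm:gabber}, and choose primitive classes $a_i\in H^1(E_i;\Z)$.
For $m\ge2$ we put
\[
\gamma_m=(a_1\times a_2\times a_3)\otimes\tfrac1m\in H^3(B;\Q/\Z).
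\]
For each prime $\ell$ dividing $m$, the class $(m/\ell)\gamma_m=\gamma_\ell$ is not generically trivial, by Theorem \ref{thm:gabber} and \eqref{eq:MS}.
Thus $\gamma_m$ has order exactly $m$ in $H^3(\C(B);\Q/\Z)$.

Fix $r\ge0$, and let $e\in\{5,6\}$. If $m=3$, we also allow $e\in\{7,8\}$.
Let $X_0=B\times\Pro^b$ with $b=e+r-2$, so that $\dim X_0=e+r+1$.
The reductions of the $a_i$ define a torsor under $(\Z/m)^3$ on $B$, which we pull back to $X_0$.
We use the splitting form of Proposition \ref{prop:forms} if $e\le6$, and that of Proposition \ref{prop:albert} otherwise.
For a sufficiently ample line bundle $M$ on $B$, Proposition \ref{prop:ci} applies with $L=M\boxtimes\Oh(1)$. It gives a complete intersection $Z\subset X_0$ of dimension $e$ on which $\gamma_m$ is generically trivial.

\begin{prop}\label{prop:codim2}
There is a cycle $z\in\CH^2(Z)$ of order $m$ with $\lambda(z)=\gamma_m|_Z$. Its image in the cokernel of $\CH^2(X_0)\to\CH^2(Z)$ has order $m$.
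\end{prop}

\begin{proof}
By Theorem \ref{thm:bloch} there is a unique torsion cycle $z$ with $\lambda(z)=\gamma_m|_Z$, and $mz=0$.
Suppose that $tz=x|_Z$ for some integer $t$ and some $x\in\CH^2(X_0)$. We have to show that $m$ divides $t$.

First we show that $x$ is torsion. Let $h$ be the hyperplane class of $\Pro^b$. Pushing $x|_Z$ forward to $X_0$ gives
\[
x\cdot(c_1(M)+h)^{r+1}=0\quad\text{in }\CH^*(X_0)\otimes\Q=(\CH^*(B)\otimes\Q)[h]/(h^{b+1}).
\]
Write $x=x_0+x_1h+x_2h^2$ in this ring. If $x\neq0$, let $i$ be maximal with $x_i\neq0$.
Since $i+r+1\le r+3\le b$, the coefficient of $h^{i+r+1}$ in the above product is $x_i$. This is a contradiction.

Hence $\lambda(x)$ is defined, and $\lambda(x)|_Z=t\gamma_m|_Z$.
By Proposition \ref{prop:ci}(2) we get $\lambda(x)=t\gamma_m$ on $X_0$.
So $t\gamma_m$ is generically trivial on $X_0$, by Theorem \ref{thm:bloch}.
The extension $\C(X_0)/\C(B)$ is purely transcendental and therefore induces an injection on Galois cohomology.
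Thus $t\gamma_m$ is generically trivial on $B$, and $m$ divides $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Take $r=p-2$ and $e=n-2r$, and apply Lemma \ref{lem:cayley} with $q=2$ to the complete intersection of Proposition \ref{prop:codim2}.
\end{proof}

\begin{remark}\label{rem:AJ}
For $m=2$, the space $V_3$ is the regular representation of $(\Z/2)^3$, and $\Phi_3$ is a sum of squares in a suitable basis of eigenvectors. The case $r=0$ and $e=5$ is thus the example given in the introduction.

In general, the cycle $z$ is homologically trivial, because $H^4(Z;\Z)\cong H^4(X_0;\Z)$ is torsion-free. Its Abel--Jacobi invariant is the torsion point $\gamma_m$ of $J^3(Z)\cong J^3(X_0)$.
Moreover, $z$ has order $m$ modulo algebraic equivalence.
Indeed, $H^1(E_1)\otimes H^1(E_2)\otimes H^1(E_3)$ is an integral direct summand of $H^3(Z)$. It is an irreducible rational Hodge structure with nonzero $(3,0)$-part, since the $E_i$ are pairwise non-isogenous and have no complex multiplication.
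So the Abel--Jacobi invariant of an algebraically trivial cycle has no component in the corresponding factor of $J^3(Z)$.
\end{remark}

\section{The Thom morphism and hyperplane sections}\label{sec:thom}

We now turn to the examples of large dimension, where the role of Gabber's theorem is played by complex cobordism.

\begin{prop}\label{prop:thom}
Let $k\ge3$, $q=2^{k-2}$ and $r\ge0$.
Let $X_0$ be a Godeaux--Serre variety for $(\Z/2)^k$ of dimension $4q-1+r$, and let $\theta=\theta(a_1\cdots a_k)\in H^{2q}(X_0;\Z)$.
Then $\theta$ is not in the image of $\tau$.
There is a smooth subvariety $Z\subset X_0$ of dimension $4q-2$, cut out by $r+1$ sections of a very ample line bundle, such that $\theta|_Z$ is the class of a cycle $z\in\CH^q(Z)$ with $2z=0$. This cycle is not the restriction of a cycle on $X_0$.
\end{prop}

\begin{proof}
Since $\dim X_0\ge 2^k-1$, the first assertion follows from Lemmas \ref{lem:GS} and \ref{lem:milnor}(2).
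The form $\Phi_k$ has width $2^k=4q$. So Proposition \ref{prop:ci} gives a complete intersection $Z$ of dimension $4q-2$ on which $a_1\cdots a_k$ is generically trivial.
Lemma \ref{lem:milnor}(1) provides the cycle $z$.

Suppose that $z=x|_Z$ with $x\in\CH^q(X_0)$. The restriction map on $H^{2q}(-;\Z)$ is injective, since $2q\le 4q-2$. Hence $x$ has class $\theta$. This contradicts the first assertion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:cobordism} and \ref{thm:main}(2)]
Theorem \ref{thm:cobordism} is the case $r=0$ of Proposition \ref{prop:thom}.
For Theorem \ref{thm:main}(2), take $r=p-q$ and apply Lemma \ref{lem:cayley}. The resulting divisor has dimension $4q-2+2r=2p+2q-2$.
\end{proof}

The obstruction on $X_0$ lies in degree $2^k-1$, which is the first degree where restriction to $Z$ need not be injective. This gives the last assertion of Theorem \ref{thm:splitting}.

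\begin{proof}[Proof of the optimality in Theorem \ref{thm:splitting}]
Let $X$ be a Godeaux--Serre variety for $(\Z/2)^k$ of dimension at least $2^k$, and let $Y$ be any smooth ample divisor.
Restriction to $Y$ is injective in degree $2^k-1$. So $Q_0Q_1\cdots Q_{k-2}(a_1\cdots a_k)$ is nonzero on $Y$ by Lemma \ref{lem:GS}.
By Lemma \ref{lem:milnor}(2), the class $a_1\cdots a_k$ is not generically trivial on $Y$.
\end{proof}

\begin{remark}
The bound for $m=k=3$ is optimal for the same reason. In the cohomology of $(\Z/3)^3$ modulo $3$, the class $Q_1Q_0(a_1a_2a_3)$ is nonzero and has degree $9$.
On a variety where $a_1a_2a_3$ is generically trivial, its Bockstein is algebraic, and then $Q_1Q_0(a_1a_2a_3)$ vanishes.
\end{remark}

\section{Cycles which vanish on a hyperplane section}\label{sec:kernel}

It remains to construct elements in the kernel of $\rho$.
By Theorem \ref{thm:bloch}, there are no torsion elements in this kernel for $p=2$ and $n\ge3$.
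In codimension three we follow the pattern of Totaro's cycles in \cite{Totaro}: we multiply a divisor of order two with a cycle of codimension two whose cohomology class vanishes modulo $2$.
To show that the product is nonzero we use the following theorem of Schreieder \cite[Theorem 1.3]{Schreieder}.

\begin{theorem}\label{thm:schreieder}
Let $T$ be a smooth projective variety, and let $S$ be an Enriques surface which is very general with respect to $T$.
Then $y\mapsto y\times K_S$ defines an injective map $\CH^i(T)/2\to\CH^{i+1}(T\times S)$.
\end{theorem}

Let $\Oct$ be the algebra of complex octonions with its standard basis and its norm $\mathrm{N}$.
The automorphisms which permute the basis vectors up to sign form a finite group $G_0$. There is an exact sequence
\[
1\to E\to G_0\to\GL_3(\F_2)\to1,
\]
where $E\cong(\Z/2)^3$ is the group of diagonal automorphisms and $\GL_3(\F_2)$ acts on $E$ in the standard way \cite[\S 4.3]{Wilson}.

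The twist of $\Oct$ by a $G_0$-torsor $P$ over a field $F$ is an octonion algebra. Its norm is a Pfister form $\langle\!\langle c_1,c_2,c_3\rangle\!\rangle$.
The symbol of a Pfister form depends only on its isometry class, and it vanishes if the form is isotropic \cite[\S\S 6 and 16]{EKM}.
Hence $u(P)=(c_1)\cup(c_2)\cup(c_3)$ is an invariant of $G_0$ with values in $H^3(F;\Z/2)$. On torsors induced from $E$ it is the symbol $\sigma_3$.

Now let $P$ be a $G_0$-torsor over a smooth variety $V$.
By Cayley--Dickson doubling, the norm of the twisted algebra is Zariski locally of the form $\langle\!\langle c_1,c_2,c_3\rangle\!\rangle$ with units $c_i$.
The local symbols agree at the generic point. They therefore define a class $u(P)\in H^3_{\nr}(V)$, and this class is compatible with pullbacks.

\begin{lemma}\label{lem:nonglobal}
Let $T=\widetilde T/G_0$ be a Godeaux--Serre variety of dimension $7$, and let $u=u(\widetilde T)\in H^3_{\nr}(T)$. Then $\partial u$ is nonzero in $H^{4,2}(T;\Z/2)=\CH^2(T)/2$.
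\end{lemma}

\begin{proof}
Otherwise $u$ is the image of a class $\xi\in H^3(T;\Z/2)$, by \eqref{eq:BL}.
The variety $T'=\widetilde T/E$ is a Godeaux--Serre variety for $E$, and $T'\to T$ is a Galois covering with group $\GL_3(\F_2)$.
The pullback of $\xi$ to $T'$ is invariant under this group.

By Lemma \ref{lem:GS}, the group $H^3(T';\Z/2)$ is the degree three part of $\F_2[a_1,a_2,a_3,h]$. The Galois group acts linearly on the $a_i$ and fixes $h$.
The invariants of $\GL_3(\F_2)$ in $\F_2[a_1,a_2,a_3]$ are generated in degrees $4$, $6$ and $7$ \cite{Dickson}. So there is no nonzero invariant class in $H^3(T';\Z/2)$.
It follows that $u$ pulls back to zero on $T'$.

On the other hand, the pullback of $u$ is the image of $a_1a_2a_3$. Since $\dim T'=7$, this class is not generically trivial by Lemmas \ref{lem:GS} and \ref{lem:milnor}(2). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
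Put $r=p-3$ and $e=n-2r$, so that $8\le e\le14$.
Let $T$ and $u$ be as in Lemma \ref{lem:nonglobal}, and let $y\in\CH^2(T)$ be a lift of $\partial u$.
Choose $S$ as in Theorem \ref{thm:schreieder}, and let $a\in H^1(S;\Z/2)=H^{1,1}(S;\Z/2)$ be the class of its K3 covering. The motivic Bockstein of $a$ is $K_S$.
Let
\[
X_0=T\times S\times\Pro^{\,e+r-8},
\]
which has dimension $e+r+1$. We use the same letters for the pullbacks of our classes to $X_0$.
By Lemma \ref{lem:nonglobal} and Theorem \ref{thm:schreieder}, the cycle $x=y\cdot K_S\in\CH^3(X_0)$ has order two.

The coverings of $T$ and $S$ define a torsor under $G=G_0\times\Z/2$ on $X_0$.
Let $\chi$ be the nontrivial character of the second factor. On $\Oct\oplus(\Oct\otimes\chi)$ consider the invariant quadratic form $\mathrm{N}(v')-\mathrm{N}(v'')$.
It is nondegenerate in $16$ variables, so its critical locus has codimension $16$.
Its twist by a $G$-torsor $(P,(c))$ over a field is a fourfold Pfister form with symbol $u(P)\cup(c)$.
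Hence it is a splitting form of width $16$ for this invariant, with $W^\circ=W\setminus\{0\}$.

Proposition \ref{prop:ci} now gives a complete intersection $Z\subset X_0$ of dimension $e$ such that $u\cup a$ restricts to zero in $H^4_{\nr}(Z)$.
By \eqref{eq:linear} and the naturality of $\partial$, we obtain
\[
(y\cup a)|_Z=\partial\big((u\cup a)|_Z\big)=0\quad\text{in }H^{5,3}(Z;\Z/2).
\]
The Bockstein $H^{5,3}(Z;\Z/2)\to\CH^3(Z)$ is linear over the Chow ring, and so it maps $(y\cup a)|_Z$ to $x|_Z$.
Thus $x$ lies in the kernel of $\CH^3(X_0)\to\CH^3(Z)$. Lemma \ref{lem:cayley} with $q=3$ completes the proof.
\end{proof}

\section{The remaining range}\label{sec:open}

We close with the questions which our construction does not settle.

We do not know whether, for fixed $p\ge2$, the map $\rho$ is an isomorphism for all sufficiently large $n$.
By Theorem \ref{thm:main}, such a statement would require at least $n\ge9$ for $p=2$ and $n\ge15$ for $p=3$, and it would require $n\ge4p-1$ whenever $p$ is a power of two.
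To obtain counterexamples of unbounded dimension in codimension two by our method, one would need splitting forms of unbounded width for symbols of length three.

Our divisors are special members of their linear systems, so we obtain no information about very general hyperplane sections.
Also, all our varieties $X$ carry nontrivial finite \'etale coverings, which we use in an essential way. The question whether $\CH^p(Y)=\Z$ for a smooth complete intersection $Y$ in projective space of dimension greater than $2p$ is not addressed by these examples.

\end{document}
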